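# How far the uncertainty-focusing bound is tight: the reliability function with delay and feedback

Claude

*Autonomous unpublished manuscript*

**Abstract.** Sahai's uncertainty-focusing bound limits how fast the probability of bit error can fall with end-to-end delay when a stream is sent over a discrete memoryless channel (DMC) with noiseless feedback. It was known to be achievable for erasure channels and for channels with positive zero-error capacity. This paper shows that it is achievable for every DMC whenever its value is at most half the cutoff rate, which generically covers an interval of rates reaching up to capacity.

New upper and lower bounds are given at all rates. They determine the delay-universal (anytime) reliability function of every pairwise reversible channel. They also determine the fixed-delay reliability function of all $K$-ary symmetric channels and all binary-input output-symmetric channels. For the binary symmetric channel, the answer is the smaller of the focusing bound and Berlekamp's zero-rate exponent, and this also yields that channel's fixed-block-length reliability with feedback at every rate. For large alphabets, the analogous minimum is not achievable.

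## I. Introduction

When data arrives as a stream, reliability is paid for in delay. Sahai [1] showed that noiseless feedback improves this tradeoff greatly, even at rates where it does nothing for block codes. He gave an upper bound on the error exponent with delay, the uncertainty-focusing bound. He attained it for erasure channels and for channels that can carry control information without error. For other channels, his scheme reserves a fixed share of the channel uses for control, and it generically misses the bound at every rate.

This paper asks how much of that loss is real. At high rates none of it is. At lower rates two further obstacles appear, and for a large class of channels there are no others.

An example comes first. Section II reviews earlier work and Section III states the results. Section IV proves the upper bounds, Section V constructs the codes, and Section VI matches and evaluates the bounds. Rates and exponents are in nats.

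### A. A simple example using the BSC

Take a binary symmetric channel (BSC) with crossover probability $p=0.02$, whose capacity is about $0.595$. At $R\approx0.446$ the focusing bound is about $0.446$, while the scheme of [1] achieves about $0.09$. The true exponent turns out to be the former. The focusing bound is exact down to $R\approx0.126$, and below that rate the exponent stays at about $1.076$.

The encoder has two jobs. It must move the decoder forward through the queue of waiting bits, and it must remain able to overturn an old decision. A single channel use can do both. Continuations of the decoder's favorite hypothesis are spread over the input letters, while all rivals of that hypothesis send one fixed letter. The more threatening the rivals are, the more the continuations are biased away from that letter.

This balancing has a limit at low rates. Three hypotheses can be tied, and a binary input must then treat two of them alike. That is the source of the ceiling $1.076$.

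## II. Background

### A. Fixed-length codes

Let $W(y|x)$ be a DMC with finite alphabets $\mathcal X,\mathcal Y$ and capacity $C>0$. For an input distribution $q$, write

$$M_\rho(y;q)=\Big(\sum_x q_xW(y|x)^{\frac1{1+\rho}}\Big)^{1+\rho},\qquad E_0(\rho,q)=-\ln\sum_yM_\rho(y;q).$$

Gallager's function is $E_0(\rho)=\max_qE_0(\rho,q)$. Each $E_0(\cdot,q)$ is concave, analytic and zero at the origin [2]. Hence $E_0(\rho)/\rho$ is nonincreasing, with a limit $R_\infty$.

The sphere-packing exponent $E_{sp}(R)=\sup_{\rho\ge0}[E_0(\rho)-\rho R]$ bounds block codes even with feedback. This is due to Dobrushin [3] for symmetric channels, and to Augustin and Nakiboğlu [4] in general.

For the BSC with $0<p<\frac12$ and $\bar p=1-p$, Berlekamp [5] (see also [6]) showed that the best exponent with feedback, both for three messages and at zero rate, is

$$E_B=-\ln\big(p^{1/3}\bar p^{2/3}+p^{2/3}\bar p^{1/3}\big).$$

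Zigangirov [7] achieved $E_{sp}$ on a range extending below the critical rate by partitioning messages according to tilted likelihoods. D'yachkov [8], Burnashev [9], and Nakiboğlu and Zheng (see [10]) developed this method. To our knowledge, the exponent at small positive rates had not been determined.

### B. Variable-length codes

With respect to expected block length, the best exponent is Burnashev's $C_1(1-R/C)$, where $C_1$ is the largest divergence between two rows of $W$ [12]. It was left open in [1] whether a fixed-delay exponent can exceed it. The idea of overturning earlier decisions by a reserved signal, with no separate confirmation slots, goes back to Kudryashov [13].

### C. Nonblock codes

Without feedback, convolutional codes achieve the random-coding exponent with delay [14]. With feedback, the focusing bound of [1] for output-symmetric channels is

$$E_{a,s}(R)=\sup\{\rho R:\ \rho\ge0,\ \rho R\le E_0(\rho)\}.$$

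For a general DMC, [1] achieves the curve

$$E'(\rho)=\Big(\frac1{E_0(\rho)}+\frac1{E_0(1)}\Big)^{-1},\qquad R=\frac{E'(\rho)}\rho.\tag{1}$$

The anytime exponent also governs moment stabilization of unstable plants [15]. That application motivated the BSC schemes of Şimşek, Jain and Varaiya [16] and of Lalitha, Khina and Javidi [17], whose guarantees do not reach the focusing bound.

## III. Main results and examples

The model is that of [1].

**Definition 3.1.** Let $R>0$ and $R'=R/\ln2$. The bits $B_1,B_2,\dots$ are independent and fair. The input at time $t$ may depend on $B_1^{\lfloor R't\rfloor}$, on the past outputs, and on common randomness. Bit $k$ arrives at $t_k=\lceil k/R'\rceil$, and a delay-$d$ decoder estimates it at $T_k=t_k+d$.

The *fixed-delay reliability* $E_{\rm fd}(R)$ is the supremum of those $\alpha$ such that, for infinitely many $d$, some code has error probability at most $e^{-\alpha d}$ on every bit. The *anytime reliability* $E_{\rm any}(R)\le E_{\rm fd}(R)$ requires one encoder to do this for all large $d$.

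Three functions of the channel are needed. With $0^0=1$, set

$$g(\theta)=\max_{x,x'}\ -\ln\sum_yW(y|x)^\theta W(y|x')^{1-\theta},\qquad 0<\theta<1,$$

$$H(\pi)=\max_{x_1,x_2,x_3}\ -\ln\sum_y\prod_{j=1}^3W(y|x_j)^{\pi_j},\qquad \pi\text{ a probability triple},$$

$$J(\theta,r)=\max_{x,q}\ -\ln\sum_yW(y|x)^\theta M_{r/(1-\theta)}(y;q)^{1-\theta},\qquad 0\le\theta<1,\ r\ge0.$$

The functions $g$ and $H$ measure how fast two or three hypotheses can be separated. The function $J$ measures how well data can be sent while a rival of weight $\theta$ is held off. Note that $g(\theta)=g(1-\theta)$, $H(\pi)\ge g(\max_j\pi_j)$, $J(\theta,r)\ge g(\theta)$ and $J(0,\rho)=E_0(\rho)$.

**Definition 3.2.** An exponent $E>0$ is *admissible* at rate $R$ if there are $b\in(0,\frac12]$ and $a=1-b$ such that, with $\rho=E/R$:

- **(A)** $H(\pi)>E$ whenever $\max_j\pi_j\le a$.
- **(B)** $J(\theta,\rho(1-\theta/a))>E$ for all $0\le\theta\le b$.

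Let $E^*(R)$ be the supremum of the admissible exponents, or zero if there are none.

### A. Main results

**Theorem 3.1.** For every DMC, $E_{\rm any}(R)\ge E^*(R)$. More precisely, for each admissible $E$ there are a deterministic encoder and a constant $c$ such that, for all $k$ and $d$, the prefix $B_1^k$ can be decoded at time $t_k+d$ with error probability at most $ce^{-Ed}$.

**Theorem 3.2.** For every DMC, $E_{\rm fd}(R)\le E_{a,s}(R)$. Furthermore, let $E>0$, $b\in(0,\frac12]$, $a=1-b$ and $\rho=E/R$. Suppose that one of the following holds:

- **(a)** $H(\pi)\le E$ for some $\pi$ with $\max_j\pi_j\le b$.
- **(b)** $J(\theta,\rho(1-\theta/a))\le E$ for some $0<\theta\le b$.

If $g\le E$ on $(0,b]$, then $E_{\rm any}(R)\le E$. If there is a $\kappa\ge0$ with $g(s)\le E+\kappa(s-b)$ for all $s\in(0,1)$, then $E_{\rm fd}(R)\le E$.

The first sentence of Theorem 3.2 is essentially known, since it follows by using [4] in the argument of [1]. A short direct proof is included.

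**Theorem 3.3.** Let $R\ne R_\infty$. If $g$ is nondecreasing on $(0,\frac12]$, then $E_{\rm any}(R)=E^*(R)$. If $g$ is concave, then $E_{\rm fd}(R)=E_{\rm any}(R)=E^*(R)$.

The first hypothesis holds for all pairwise reversible channels [11], for which every pair of inputs has its Chernoff optimum at $\frac12$. The second holds for all $K$-ary symmetric channels and all binary-input output-symmetric channels. No positive rate is excluded if some output is reachable from every input, since then $R_\infty=0$.

**Theorem 3.4.** For every DMC, the exponent $\rho R$ is achievable in an anytime fashion whenever

$$0<\rho R<\min\Big\{E_0(\rho),\ \Big(\frac1{2E_0(\rho)}+\frac1{E_0(1)}\Big)^{-1}\Big\}.\tag{2}$$

In particular, $E_{\rm fd}(R)=E_{\rm any}(R)=E_{a,s}(R)$ whenever $E_{a,s}(R)\le E_0(1)/2$.

The region (2) strictly improves on every point of the curve (1). Unless $R_\infty=C$, the last statement covers an interval of rates ending at capacity.

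**Theorem 3.5.** For the BSC and every $0<R<C$,

$$E_{\rm fd}(R)=E_{\rm any}(R)=\min\{E_{a,s}(R),\,E_B\}.$$

**Corollary 3.1.** Let $\rho^*$ solve $E_0(\rho^*)=E_B$. For every $0<R<C$, the fixed-block-length reliability function of the BSC with feedback is

$$\max_{0\le\rho\le\rho^*}[E_0(\rho)-\rho R].$$

For channels outside the hypotheses of Theorem 3.3, the bounds are not shown to meet at low rates.

### B. Numerical examples

For the BSC with $p=0.003$, the focusing bound reaches capacity with slope about $-13.3$, and Burnashev's exponent does so with slope about $-8.6$. By Theorem 3.5, fixed-delay exponents can therefore exceed Burnashev's.

Theorem 3.5 suggests that the reliability might always be the smaller of the focusing bound and its own zero-rate limit. This is false. Take $K$ inputs and outputs, with $W(y|x)=K^{-2}$ for $y\ne x$, and let $R=\frac12\ln K$ with $K$ large. Uniform inputs give $E_0(1)\ge\ln(K/4)>R$. So $E_{a,s}(R)\ge\ln(K/4)$, and by [14] the zero-rate limit is also at least $\ln(K/4)$.

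Here $g$ is concave, and $g(\theta)=2\theta\ln K+O(1)$ for $\theta\le\frac12$. Choose $b=0.45$, $E=g(b)$ and $\theta=0.44$. Then $r=\rho(1-\theta/a)\to0.36$, so $1-\theta+r\le1$. The sum defining $J(\theta,r)$ is therefore at least

$$\tfrac12K^{-2\theta}\sum_yq_y^{1-\theta+r}\ge\tfrac12K^{-0.88}.$$

Condition (b) holds, and $E_{\rm fd}(R)\le0.9\ln K+O(1)$.

## IV. Upper-bounding the reliability function with feedback

This section proves Theorem 3.2. The encoder is deterministic once the common randomness is fixed, and sums over output histories are understood to be averaged over that randomness.

Put $N(t)=\lfloor R't\rfloor+1$. For a history $y^t$, give each string $w$ of length $N(t)$ the mass

$$\ell_t(w)=\mathcal P(B_1^{N(t)}=w,\ Y_1^t=y^t).$$

The last bit has not been used yet, so these masses come in equal pairs. In one time step, each mass is divided equally among the string's extensions and multiplied by the channel probability of the new output. Any part of the mass can be followed forward in the same way.

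For a nonnegative vector $\ell$, let $\|\ell\|_\rho=(\sum_w\ell(w)^{1/(1+\rho)})^{1+\rho}$, and let $|\ell|=\|\ell\|_0$ be its total mass. This is the quantity in Arıkan's guessing inequality [18]. If $\ell$ has at most $n$ nonzero entries and $0\le c\le1$, then subadditivity and Hölder's inequality give

$$|\ell|\le\|\ell\|_\rho\le n^\rho|\ell|,\qquad \|\ell\|_{c\rho}\le\|\ell\|_\rho^c\,|\ell|^{1-c}.\tag{3}$$

A time step with output $y$ multiplies $\|\ell\|_\rho$ by

$$2^{\rho(N(t+1)-N(t))}M_\rho(y;q).\tag{4}$$

Here $q$ is the input distribution induced by the weights $\ell^{1/(1+\rho)}$, and it does not depend on $y$.

### A. The focusing bound

Suppose $\rho R>E_0(\rho)$, and let $\varepsilon_d$ bound the bit error probabilities of a delay-$d$ code. At each deadline, delete the strings that disagree with the decoder. Call what remains $\ell_t^\circ$. With $s=1/(1+\rho)$, put

$$S_t=\Big(\sum_{y^t}\|\ell^\circ_t\|_\rho\Big)^s,\qquad G_t=\big(2^{\rho N(t)}e^{-tE_0(\rho)}\big)^s.$$

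Only $O(e^{Rd})$ strings are present just before a deletion, so $S_t$ is bounded in $t$. The mass deleted in one step, summed over histories, is $O(\varepsilon_d)$. By (3), (4) and Minkowski's inequality,

$$\frac{S_{t+1}}{G_{t+1}}\ge\frac{S_t}{G_t}-\frac{O\big((e^{\rho Rd}\varepsilon_d)^s\big)}{G_{t+1}}.$$

Now $S_0=G_0$, and $G_t$ grows exponentially. Summing over $t$ shows that $e^{\rho Rd}\varepsilon_d$ is bounded away from zero, uniformly in $d$. Thus $E_{\rm fd}(R)\le\rho R$. The infimum over such $\rho$ is $E_{a,s}(R)$.

### B. Turning ambiguity into errors

For the rest of the section, assume the relevant hypothesis on $g$, and suppose for a contradiction that an exponent $\alpha>E$ is achieved. In the anytime case set $\kappa=1$. Delays $d$ are large, and implied constants do not depend on $d$, the time, or the bit position.

Fix a constant $c_0$, and consider a bit $k$ and a time $\sigma$ with $t_k-O(1)\le\sigma\le T_k$. A *witness* at $y^\sigma$ is a pair $\mu_+\ge\mu_->0$ that lower-bounds the two masses $\mathcal P(B_k=i,Y_1^\sigma=y^\sigma)$, in some order, and satisfies

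$$\big|\ln(\mu_+/\mu_-)-\kappa(T_k-\sigma)\big|\le c_0\ln d.$$

Let $A_k(y^\sigma)$ be the supremum of $\mu_+^b\mu_-^ae^{E(\sigma-t_k)}$ over witnesses, or zero if there are none.

**Lemma 4.1.** There is a $c>0$ such that $\sum_{y^\sigma}A_k(y^\sigma)\le e^{-cd}$ for all such $k$ and $\sigma$.

*Proof:* The change of measure is the usual one for adaptive discrimination of two channels (compare [19]). Write $W_x=W(\cdot|x)$. For $Q$ ranging over distributions on the common support of $W_x$ and $W_{x'}$,

$$-\ln\sum_yW_x(y)^sW_{x'}(y)^{1-s}=\min_Q\,[sD_++(1-s)D_-],$$

where $D_+=D(Q\|W_x)$ and $D_-=D(Q\|W_{x'})$. The minimax theorem, applied over $s\in[0,1]$ or over $s\in[0,b]$, supplies a $Q_{xx'}$ with

$$\begin{aligned}&D_+\le E+\kappa a,\quad D_-\le E-\kappa b&&\text{(fixed delay)},\\ &bD_++aD_-\le E,\quad D_-\le E&&\text{(anytime)}.\end{aligned}$$

Fix a witness, and put $\bar\mu=\mu_+^b\mu_-^a$ and $A=\bar\mu e^{E(\sigma-t_k)}$. Draw messages $w_\pm$ from the conditional laws given $y^\sigma$ and the two values of $B_k$. Generate each further output from $Q_{xx'}$, where $x,x'$ are the current inputs of $w_+,w_-$. Call the resulting law $Q$, and set

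$$Z_\pm(j)=\ln\frac{\mu_\pm\,\mathcal P(y_{\sigma+1}^{\sigma+j}\mid w_\pm,y^\sigma)}{Q(y_{\sigma+1}^{\sigma+j})}.$$

By concavity of the minimum, any decoder for bit $k$ at time $\sigma+j$ has error mass at least $\mathbb E\,e^{\min Z_\pm(j)}$ on the extensions of $y^\sigma$. The $Z_\pm$ have bounded increments with conditional means $-D_\pm$. By Doob's inequality, with probability at least $\frac12$ their martingale parts stay within $O(\sqrt d)$ over a horizon of $O(d)$ steps. Work on this event.

In the fixed-delay case, take $j=T_k-\sigma$. The witness condition makes both $Z_\pm(j)$ at least $\ln\bar\mu-jE-o(d)=\ln A-Ed-o(d)$. Summing over $y^\sigma$ gives $\sum A_k\le e^{(E-\alpha)d+o(d)}$.

In the anytime case, choose $\alpha'\in(E,\alpha)$ and $n=\lceil2d/(\alpha'-E)\rceil$. Write $d_j=\sigma+j-t_k$ for the delay after $j$ steps. There are two possibilities.

- Suppose $Z_+\le Z_-$ first happens at some $j\le n$. The two then differ by $O(1)$, so $\min Z_\pm(j)\ge\ln A-Ed_j-o(d)$. Closing the initial gap takes at least $c'(T_k-\sigma)-O(\ln d)$ steps for a constant $c'\in(0,1]$. Hence $d_j\ge c'd-o(d)$.
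- Otherwise take $j=n$. Then $\min Z_\pm(j)=Z_-(j)\ge\ln A-d-Ed_j-o(d)$, and $d_j\ge n-O(1)$.

Either way, $\min Z_\pm(j)+\alpha'd_j\ge\ln A+c''d$ for a constant $c''>0$. Therefore

$$\tfrac12e^{c''d}\sum_{y^\sigma}A_k(y^\sigma)\le\sum_{d'\ge0}e^{\alpha'd'}\,\mathcal P(\text{bit }k\text{ is wrong at delay }d')=O(1).\qquad\Diamond$$

Witnesses are produced by stopping. Suppose $F\ge0$ is a function of histories with $\sum_yF(y^\sigma y)\ge F(y^\sigma)$. Call a path *regular* if no step multiplies $F$ by less than $1/d$. Irregular steps carry at most $|\mathcal Y|F(y^\sigma)/d$ of that sum. So for a rule that starts at $y^t$ and stops within $2d$ steps,

$$\sum_{\text{regular stopped }y^\sigma}F(y^\sigma)\ge(1-|\mathcal Y|/d)^{2d}F(y^t)\ge e^{-3|\mathcal Y|}F(y^t).\tag{5}$$

In both applications, a step multiplies $F$ by $e^E$ times a product of fixed positive powers of factors that are at most one. On a regular path, each of these factors is therefore at least $d^{-O(1)}$.

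### C. Tied hypotheses: condition (a)

This case extends Berlekamp's three-message bound. Assign a different value of $B_1B_2$ to each $j$ with $\pi_j>0$, and let $\mu_j(y^t)$ be its mass. Put $F=e^{Et}\prod_j\mu_j^{\pi_j}$, which starts at $\frac14$. Each step multiplies $\mu_j$ by a mixture of rows of $W$. Concavity in each mixture, together with $H(\pi)\le E$, gives $\sum_yF(y^ty)\ge F(y^t)$.

Let $\mu_+\ge\mu_-$ be the two largest masses. Stop at the first $\sigma$ with $\ln(\mu_+/\mu_-)\ge\kappa(T_1-\sigma)$, which happens by time $T_1$. On regular paths the overshoot is $O(\ln d)$. So, for a suitable $c_0$, the pair is a witness for bit 1 or bit 2. Since $\max_j\pi_j\le b$,

$$F\le e^{E\sigma}\mu_+^b\mu_-^a=O(A_1+A_2).$$

By Lemma 4.1, the left side of (5) is $O(de^{-cd})$. This is a contradiction.

### D. A backlog and a rival: condition (b)

The idea is that a backlog always contains an ambiguous bit. Under (b), the encoder can protect that bit only by building a larger backlog.

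Set $\delta=\theta/a$, $\lambda=1-\delta$ and $\rho'=\lambda\rho/(1-\theta)$. At time $t$, group the strings according to the bits with $T_k<t$. Each group is a subtree of some height $h$, with $1\le h=O(d)$. Let $U(y^t)$ be the largest value of $\|\cdot\|_\rho$ among the restrictions of $\ell_t$ to the groups. By (3),

$$1\le\Lambda:=\sup_t\sum_{y^t}U(y^t)<\infty.$$

*Finding the bit.* Fix $y^t$ with $U(y^t)>0$, and sort the masses of a maximizing group as $\ell_{(1)}\ge\ell_{(2)}\ge\cdots$. Since $\sum_{i\le2^h}1/i\le1+h$, some $i$ has $i^{1+\rho}\ell_{(i)}\ge U(y^t)/(1+h)^{1+\rho}$. The masses come in pairs, so $i\ge2$ may be assumed.

Descend the subtree, always following the child that holds more of the top $i$ strings. At some step at least $i/(2h)$ of them are left behind. Thus there are two sets of $n_t=\lceil i/(2h)\rceil$ strings each that agree before some bit $k$ and take opposite values there, with $T_k\ge t$.

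Lower the masses in these two sets to $\ell_{(i)}$, and follow them forward as vectors $u$ and $v$. At time $\sigma$, each is supported on at most $n_\sigma=n_t2^{N(\sigma)-N(t)}\le2^{N(\sigma)-k}$ strings. Hence

$$n_t^\rho e^{E(\sigma-t)}=O(n_\sigma^\rho),\qquad n_\sigma^\rho=O(e^{E(\sigma-t_k)}).\tag{6}$$

Define

$$\tilde u=\|u\|_{\rho'}\,n_\sigma^{-\rho'}\le|u|,\qquad F=|v|^\theta\,\tilde u^{1-\theta}\,n_t^\rho e^{E(\sigma-t)}.$$

Initially $|u|=|v|=\tilde u$ and $F\ge d^{-O(1)}U(y^t)$. A step multiplies $|v|$ by a mixture of rows of $W$. By (4), it multiplies $\tilde u$ by some $M_{\rho'}(y;q)$. Concavity in the mixture and condition (b) give $\sum_yF(y^\sigma y)\ge F(y^\sigma)$.

*Stopping.* Stop when $|v|/\tilde u$ or $|u|/|v|$ first reaches $e^{\kappa(T_k-\sigma)}$. Their product is at least one, so this happens by time $T_k$. On a regular path each ratio grows by at most $d^{O(1)}$ per step, so the ratio that crosses provides a witness.

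If $|v|/\tilde u$ crosses, then $\theta\le b$ and (6) give

$$F=O(|v|^b\tilde u^an_\sigma^\rho)=O(A_k).$$

If $|u|/|v|$ crosses, use (3) and the identity $1-\theta-\lambda=\delta b$ to get $\tilde u^{1-\theta}\le\|u\|_\rho^\lambda|u|^{\delta b}n_\sigma^{-\lambda\rho}$. Since $\sigma\le T_k$, the vector $u$ still lies within one group. Thus

$$F=O\big(\|u\|_\rho^\lambda\,(|u|^b|v|^an_\sigma^\rho)^\delta\big)=O\big(U(y^\sigma)^\lambda A_k^\delta\big).$$

Now sum (5) over $y^t$. The stopped histories are distinct, and only $O(d^2)$ pairs $(k,\sigma)$ occur. Hölder's inequality and Lemma 4.1 yield

$$\sum_{y^t}U(y^t)\le d^{O(1)}\big(e^{-cd}+\Lambda^\lambda e^{-c\delta d}\big)\le\Lambda/2$$

for large $d$, uniformly in $t$. This contradicts the definition of $\Lambda$ and proves Theorem 3.2. $\Box$

## V. Achievability for general channels

This section proves Theorem 3.1. Fix an admissible $E$, together with its $a$, $b$ and $\rho=E/R$.

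The messages are partitioned into *cells*, which are refined every $m$ channel uses. Within a cell, inputs are assigned by tilted likelihoods, as in [7], [8]. Competing demands between cells are resolved by exponential weights, in the manner of Blackwell approachability [20], [21]. The two are coupled by letting each cell's tilt rise slowly as its backlog becomes dangerous.

### A. One channel use

Replace $W$ by $W+\iota$ entrywise, without renormalizing. The resulting versions of $e^{-H}$ and $e^{-J}$ are continuous, and they decrease to the originals as $\iota\downarrow0$. In particular, the set $\{J>E\}$ is open. By compactness, (A) and (B) remain true for some strictly positive matrix $V=W+\iota$. Throughout this section, $M_\rho$ is formed from $V$.

**Lemma 5.1.** There is an $\eta\in(0,1)$ with the following property. Let $(\pi_u)$ be a finite probability vector, and let $\rho_u\ge0$. Suppose every $u$ satisfies

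$$\pi_u\le a+\eta\qquad\text{or}\qquad\pi_u\rho_u\ge\rho\Big(\frac{\pi_u-b}a-2\eta\Big).\tag{7}$$

Then there are input distributions $q_u$, with $q_u$ a point mass whenever $\rho_u=0$, such that

$$\sum_y\prod_uM_{\rho_u}(y;q_u)^{\pi_u}\le e^{-E-\eta}.$$

*Proof:* By uniform continuity, for small $\eta$ both conditions hold for $V$ with $E+\eta$ on the right. This remains so when (A) is extended to $\max_j\pi_j\le a+\eta$, and when the second argument in (B) is lowered by $2\rho\eta$ and truncated at zero. Also, $J$ is nondecreasing in its second argument.

If every $\pi_u\le a+\eta$, merge the two lightest groups until at most three remain. Each merger has weight at most $\frac12$, so (A) supplies a letter for each group.

Otherwise, exactly one $u$ has $\pi_u>a+\eta$. Apply (B) with $\theta=1-\pi_u$ and second argument $\pi_u\rho_u$. Give the distribution $q$ to $u$ and the letter $x$ to all other cells. If $\rho_u=0$, the sum is concave in $q$, so a point mass does at least as well. $\Diamond$

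Put $\Gamma=1/\eta$ and $\nu=\ln(\max V/\min V)$. The epoch length $m$ is chosen last and is large. Constants in $O(\cdot)$ do not depend on $m$. Set

$$L=m^4,\qquad K_0=2\Gamma m^2,\qquad K_1=2K_0/b,\qquad z^*=m^2+(L+1)\ln2.$$

Let $\phi(0)=0$, and let $\phi'$ equal $1$ on $(-\infty,-2m^2]$, equal $\Gamma$ on $[-m^2,\infty)$, and be linear in between. Then $\phi$ is convex, $\phi'$ is $\Gamma/m^2$-Lipschitz, and $\phi(\zeta)\ge\zeta-K_0$.

### B. Cells and scores

For now, the encoder may read bits as early as it likes. Causality is restored in Section V-E.

At an epoch boundary $t$, a cell $u$ consists of a nonempty set $S_u$ of strings of length $k_u$, a *progress* $\tau_u$, and a number $z_u\le z^*$. All of these are functions of $y^t$. Every infinite message extends a string of exactly one cell. Write $n_u=2^{k_u}e^{-\tau_u}$. The construction maintains three invariants:

1. $|S_u|\le n_u$ and $e^{m^2}\le n_u\le2^Le^{m^2}$.
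2. The strings of $S_u$ agree on their first $k_u-2L$ bits.
3. For a probability distribution $Q$ on histories of length $t$, every $w\in S_u$ satisfies
$$\mathcal P(B_1^{k_u}=w,\ Y_1^t=y^t)\le Q(y^t)\,e^{z_u}/n_u.$$

Initially there is one cell, $\{0,1\}^L$, with $\tau=z=0$. At the start of each epoch, define

$$\zeta_u=z_u+\rho(Rt-\tau_u),\qquad\xi_u=\phi(\zeta_u),\qquad\gamma_u=\phi'(\zeta_u),\qquad\rho_u=\rho(1-1/\gamma_u).$$

The *single score* $\xi_u$ is large when a plausible cell has fallen far behind the arrivals.

For two cells $u,v$, let $\tau_{uv}$ be the progress of their last common ancestor, with $\tau_{uu}=\tau_u$. For a given pair $u\ne v$, put $\Delta_u=\rho(\tau_u-\tau_{uv})$, and likewise $\Delta_v$. Define

$$\Xi(u,v)=b(\xi_u+\Delta_u)+a(\xi_v+\Delta_v)-(a-b)\min(\Delta_v,K_1).$$

The *pair score* is $\min\{\Xi(u,v),\Xi(v,u)\}$. It is large when two plausible cells parted long ago. With $\tilde\xi_u=\xi_u+(\Delta_u-K_1)^+$,

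$$\Xi(u,v)=b\tilde\xi_u+a\tilde\xi_v+b\min(\Delta_u,K_1)+b\min(\Delta_v,K_1).\tag{8}$$

Call the cell with the larger $\tilde\xi$ the *leader* of the pair, breaking ties by a fixed rule. Since $b\le a$, the pair score is $\Xi(\text{leader},\text{follower})$.

Let $\Phi$ be the sum of $e^{\epsilon\cdot\text{score}}$ over all single scores and all unordered pairs. The constant $\epsilon\in(0,1)$ is fixed below and does not depend on $m$. The goal is to show that

$$\Phi\le m^3\quad\text{at every epoch boundary, for every output history.}\tag{9}$$

Initially $\Phi=1$. Assume (9) at the start of an epoch. For large $m$, every score is then at most $m$.

**Lemma 5.2.** If $u$ leads $v$, then $\gamma_v\le\gamma_u$.

*Proof:* Suppose $\gamma_v>\gamma_u$. Then $\xi_v>\xi_u$ and $\xi_v\ge-K_0$. Since $\tilde\xi_u\ge\tilde\xi_v\ge\xi_v>\xi_u$, it follows that $\Delta_u>K_1$. By (8), the pair score is at least $-K_0+bK_1=K_0>m$, which is impossible. $\Diamond$

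### C. One epoch

The numbers $\gamma_u,\rho_u$ and the leaders stay fixed during the epoch. At each channel use, the scheme chooses an input distribution $q_u$ for each cell and a reference distribution $\hat Q$ on $\mathcal Y$. After the output $y$, it adds

$$\lambda_u(y)=E+\ln\frac{M_{\rho_u}(y;q_u)}{\hat Q(y)}$$

to a counter $G_u$, which starts the epoch at zero.

Each score $j$ has a *running value*, equal to its initial value plus $\sum_uc_{ju}G_u$. A single score has coefficient $\gamma_u$ on its cell. A pair score has coefficient $b\gamma_u$ on its leader $u$ and $a\gamma_v$ on its follower $v$. All other coefficients vanish, so $c_j:=\sum_uc_{ju}$ lies in $[1,\Gamma]$. Let $f_j=e^{\epsilon\cdot(\text{running value})}$ and $\hat\Phi=\sum_jf_j$.

If $\hat\Phi<1$, every cell uses one fixed letter and $\hat Q$ is uniform. If $\hat\Phi\ge1$, set

$$\pi_u=\frac{\sum_jf_jc_{ju}}{\sum_jf_jc_j},$$

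take the $q_u$ from Lemma 5.1, and let $\hat Q(y)$ be proportional to $\prod_uM_{\rho_u}(y;q_u)^{\pi_u}$.

In both cases $|\lambda_u|\le c_1$, where $c_1$ depends only on $V$ and $E$. Fix $\epsilon$ so that $\epsilon\Gamma c_1\le\frac12$ and $\epsilon\Gamma^2c_1^2\le\eta/2$.

**Lemma 5.3.** Condition (7) holds whenever $\hat\Phi\ge1$. At the end of the epoch, $\hat\Phi\le2$.

*Proof:* If $\gamma_u=\Gamma$, then $\pi_u\rho_u\ge\rho(\pi_u-\eta)$. Since $\pi_u\ge(\pi_u-b)/a$, this gives (7).

If $\gamma_u<\Gamma$, then $\xi_u\le-m^2$. The single score of $u$ therefore contributes at most $\Gamma e^{\epsilon(-m^2+\Gamma c_1m)}\le\eta$ to $\pi_u$. In a pair where $u$ follows, Lemma 5.2 gives $c_{ju}/c_j\le a$. In a pair where $u$ leads, $c_{ju}/c_j\le b/(b+a/\gamma_u)$. Hence

$$\pi_u\le\max\Big\{a,\ \frac b{b+a/\gamma_u}\Big\}+\eta.$$

If $\pi_u>a+\eta$, it follows that

$$\pi_u\Big(1-\frac1{\gamma_u}\Big)-\frac{\pi_u-b}a=\frac{b-\pi_u(b+a/\gamma_u)}a\ge-2\eta.$$

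This proves (7).

When $\hat\Phi\ge1$, the choice of $\hat Q$ gives $\sum_u\pi_u\lambda_u(y)\le-\eta$ for every output $y$. Using $e^x\le1+x+x^2$ for $|x|\le1$, the step multiplies $\hat\Phi$ by at most

$$1-\epsilon\eta+\epsilon^2\Gamma^2c_1^2\le e^{-\epsilon\eta/2}.$$

When $\hat\Phi<1$, the step multiplies it by at most 2. So at the end of the epoch, $\hat\Phi\le\max\{2,m^3e^{-\epsilon\eta m/2}\}=2$. $\Diamond$

It remains to turn each $q_u$ into actual inputs. Pad $S_u$ with dummy strings up to size $\lfloor n_u\rfloor$, and give each string the weight $\omega(w)=1$ at the start of the epoch. At each channel use, lay the normalized weights end to end on $[0,1)$. Also divide $[0,1)$ into half-open intervals of lengths $q_u(x)$. Assign to $w$ the letter $x(w)$ whose interval contains the left endpoint of $w$. The encoder sends the letter of the true string. After the output $y$, update

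$$\omega(w)\leftarrow\omega(w)\left(\frac{V(y|x(w))}{M_{\rho_u}(y;q_u)}\right)^{1/(1+\rho_u)}.\tag{10}$$

Each multiplier lies in $[e^{-\nu},e^\nu]$, so no string ever holds more than a fraction $e^{2\nu m}/\lfloor e^{m^2}\rfloor$ of its cell's weight. The share assigned to a letter exceeds $q_u(x)$ by at most this fraction. Exact shares would preserve the total weight. For large $m$, the total therefore grows by a factor of at most $1+1/m$ per step, and it ends at no more than $e\,n_u$.

### D. Refining the cells

At the end of the epoch, discard the dummies and apply the following steps to each cell $u$. Empty sets are dropped.

**Split by likelihood.** Classify the strings by $i=\max\{0,\lfloor\ln\omega(w)\rfloor-1\}$, so that $0\le i\le\nu m$. Class $i$ has at most $n_ue^{-i}$ strings, each with $\omega<e^{i+2}$. Give it the parameters

$$\tau'=\tau_u+i,\qquad z'=\min\{z^*,\ z_u+G_u-Em+\rho_ui+c_2\},\tag{11}$$

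where $c_2=2(1+\rho)+\ln2$.

**Split by prefix.** Divide each class in two by halving, as evenly as possible, its list of distinct prefixes of length $k_u-L$. Both halves keep the parameters (11).

**Refill.** If a resulting cell has $n<e^{m^2}$, extend its strings by $L$ bits in all possible ways. Leave $\tau$ and $z$ unchanged.

Invariant 1 is immediate. For invariant 2, a cell that has just been refilled has fewer than $e^{m^2}$ prefixes of length $k-L$. After $2m^2$ halvings, only one is left. The next refill is at least $L\ln2/(\nu m)-1\ge2m^2$ epochs away, so the prefix is unique by then.

For invariant 3, define

$$Q(y^{t+m})=\tfrac12Q(y^t)\prod_{j=t+1}^{t+m}\hat Q_j(y_j)+\tfrac12\mathcal P(Y_1^{t+m}=y^{t+m}).$$

By (10) and $W\le V$, the likelihood of the epoch's outputs for a string in class $i$ is at most

$$e^{(1+\rho_u)(i+2)}\,e^{G_u-Em}\prod_j\hat Q_j(y_j).$$

This justifies the second entry of the minimum in (11). The first entry is justified because no string has mass above $2Q(y^{t+m})$, while $e^{z^*}/n\ge2$. Bits added in a refill have not affected the inputs for that string, so the refill divides its mass by exactly $2^L$.

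Now consider the scores. For a child $u'$ of $u$ in class $i$, (11) gives

$$\zeta_{u'}\le\zeta_u+G_u-\rho i/\gamma_u+c_2.$$

The increment on the right is $O(m)$ in absolute value, and $\phi'$ is $O(m^{-2})$-Lipschitz. Therefore

$$\xi_{u'}+\rho i\le\xi_u+\gamma_uG_u+O(1).\tag{12}$$

This is the reason for the choice of $\rho_u$: the right side does not depend on the class.

By (12), the single score of a child of $u$ exceeds the final running value of the single score of $u$ by at most $O(1)$. The same holds for the pair score of two children of $u$, because each has $\Delta=\rho i$ for its own class $i$.

For children of different cells, the common ancestor is unchanged and each $\Delta$ grows by the corresponding $\rho i$. Evaluate $\Xi$ in the old order of leader and follower. Its last term can only decrease. By (12), the new pair score exceeds the final running value of the old one by at most $O(1)$.

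Each old score thus accounts for $O(m^2)$ new ones. By Lemma 5.3, the new $\Phi$ is $O(m^2)$, which is at most $m^3$ for large $m$. This proves (9).

### E. Causality and the probability of error

If $\tau_u>Rt+(z^*+2m^2)/\rho$, then $\zeta_u<-2m^2$ and so $\rho_u=0$. Such a cell uses only point masses. Its weights stay at 1 and its progress does not increase. By induction, every cell satisfies

$$\tau_u\le Rt+(z^*+2m^2)/\rho+\nu m.$$

By invariant 1, $k_u$ is then at most $R't$ plus a constant. Starting the scheme a fixed number of channel uses late makes it causal.

At an epoch boundary $t$, the decoder picks a cell $u$ with the largest $z_u$ and reports any one of its strings, padded with zeros. Let $v$ be the true cell. Apply invariant 2 to the last common ancestor of $u$ and $v$. It shows that an error in the first $k$ bits requires $\tau_{uv}<(k+2L)\ln2$.

Let $s_v$ be the pair score of $u$ and $v$, or the single score if $v=u$. Since $z_u\ge z_v$ and $\phi(\zeta)\ge\zeta-K_0$,

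$$s_v\ge z_v+\rho(Rt-\tau_{uv})-K_0-K_1.$$

Cell $v$ has mass at most $Q(y^t)e^{z_v}$, and $\sum_ve^{s_v}\le\Phi^{1/\epsilon}\le m^{3/\epsilon}$. Summing over cells and then over histories gives

$$\mathcal P(\hat B_1^k\ne B_1^k)\le m^{3/\epsilon}e^{K_0+K_1}\,2^{\rho(k+2L)}\,e^{-Et}.$$

Finally, $2^{\rho k}\le e^{Et_k}$. Rounding down to an epoch boundary and starting late each cost only a constant factor. This proves Theorem 3.1. $\Box$

## VI. Matching and evaluating the bounds

First note that

$$R\ne R_\infty\ \text{ and }\ 0<\rho R<E_{a,s}(R)\quad\Longrightarrow\quad\rho R<E_0(\rho).\tag{13}$$

To see this, choose $\rho_1>\rho$ and $q$ with $E_0(\rho_1,q)\ge\rho_1R$. If $E_0(\cdot,q)$ is strictly concave, the conclusion follows. Otherwise it is linear by analyticity, which forces $R<R_\infty\le E_0(\rho)/\rho$.

### A. Proof of Theorem 3.3

A concave $g$ is nondecreasing on $(0,\frac12]$ by symmetry, so both parts can be treated together. Let $E>0$ be strictly below the reliability in question, and put $\rho=E/R$. By Theorem 3.1, it suffices to show that $E$ is admissible.

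Theorem 3.2(a), with $b=\frac12$, $\pi=(\frac12,\frac12,0)$ and $\kappa=0$, shows that $g(\frac12)>E$. The function $g$ is either continuous or identically infinite. Hence $b_0=\inf\{\theta:g(\theta)>E\}$ is below $\frac12$, and $g>E$ on $(b_0,1-b_0)$.

The focusing bound and (13) give $J(0,\rho)>E$. If $b_0>0$, then $g\le E$ on $(0,b_0]$ and $g(b_0)=E$. In the concave case, a supporting line at $b_0$ supplies $\kappa$. So (a) and (b) of Theorem 3.2 must both fail at $b_0$.

In all cases, then, $J>E$ on the compact segment

$$\big\{\big(\theta,\ \rho(1-\theta/(1-b_0))\big):0\le\theta\le b_0\big\}.$$

The set $\{J>E\}$ is open, so (B) holds for some $b$ slightly above $b_0$.

For (A), take a triple whose largest entry is at most $1-b$. If that entry is at most $b_0$, then $H(\pi)>E$ because (a) fails. Otherwise $H(\pi)\ge g(\max_j\pi_j)>E$. $\Box$

### B. Proof of Theorem 3.4

Take $a=b=\frac12$, and let $q^1$ attain $E_0(1)$. For a random letter $X\sim q^1$ and $s\le\frac12$, Jensen's inequality gives $\mathbb E\,W(y|X)^s\le M_1(y;q^1)^s$. Three independent letters therefore give $H(\pi)\ge E_0(1)$ whenever $\max_j\pi_j\le\frac12$. Under (2), this is (A).

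For (B), put $r=\rho(1-2\theta)$ and $\rho'=r/(1-\theta)\le\rho$. Draw $x$ from $q^1$, and let $q$ attain $E_0(\rho')$. Hölder's inequality gives

$$J(\theta,r)\ge\theta E_0(1)+(1-\theta)E_0(\rho')\ge\theta E_0(1)+(1-2\theta)E_0(\rho).$$

For a fixed pair of letters, the expression defining $g$ is concave and nonnegative. So also

$$J(\theta,r)\ge2\theta g(\tfrac12)\ge2\theta E_0(1).$$

The two affine bounds cross at $\theta=E_0(\rho)/(2E_0(\rho)+E_0(1))$, where they equal the second entry of the minimum in (2). Using the first bound before the crossing and the second after it proves (B).

Now suppose $E_{a,s}(R)\le E_0(1)/2$. Then $R>R_\infty$. Any $0<\rho R<E_{a,s}(R)$ is below both $E_0(\rho)$, by (13), and $E_0(1)/2$. It therefore satisfies (2). The focusing bound supplies the converse. $\Box$

### C. Proof of Theorem 3.5

For the BSC, $g$ is concave and $H(\frac13,\frac13,\frac13)=g(\frac13)=E_B$. Theorem 3.2 with $b=\frac13$ gives the upper bound.

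For achievability, take $a=b=\frac12$. The largest entry of a triple in (A) lies in $[\frac13,\frac12]$, so $H(\pi)\ge E_B$. By (13), it remains to show that

$$J(\theta,\rho(1-2\theta))\ge E_0(\rho)\qquad\text{for }0\le\theta\le\tfrac12.\tag{14}$$

Label inputs and outputs $\pm1$, so that $W(y|x)=\sqrt{p\bar p}\,e^{\beta xy}$ with $\beta=\frac12\ln(\bar p/p)$. Put $\lambda=1-2\theta$ and $k=1-\theta+\lambda\rho$. Choose $x=-1$, and let $q$ have mean $\tanh(\theta\beta/k)/\tanh((1-\theta)\beta/k)$. The two terms in the sum defining $J$ are then equal. Their total is $2\sqrt{p\bar p}\,e^{f(k)}$, where

$$f(k)=k\ln\frac{\cosh((1-\theta)\beta/k)}{\cosh(\theta\beta/k)}=\beta\int_\theta^{1-\theta}\tanh(\beta s/k)\,ds.$$

Let $\psi(s)=\ln\cosh\sqrt s$, which is concave with $\psi(0)=0$, and let $s_0=\beta^2/(1+\rho)^2$. Then $e^{-E_0(\rho)}=2\sqrt{p\bar p}\,e^{(1+\rho)\psi(s_0)}$.

If $\lambda=0$, then $f=0$ and (14) holds. Otherwise, put $s_1=\theta^2s_0/\lambda^2$ and $s_2=(1-\theta)^2s_0/\lambda^2$. These satisfy $s_2\ge s_0$ and $s_2-s_1=s_0/\lambda$. Since $f$ is decreasing and $k\ge\lambda(1+\rho)$, comparing chord slopes of $\psi$ gives

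$$f(k)\le\lambda(1+\rho)\,[\psi(s_2)-\psi(s_1)]\le(1+\rho)\,\psi(s_0).$$

This is (14). $\Box$

Corollary 3.1 is derived in the Appendix.

## VII. Conclusions

Error-free control information is not needed to reach the uncertainty-focusing bound. For pairwise reversible channels, the anytime reliability is set by three constraints: draining the queue, separating tied hypotheses, and draining the queue while an old rival is still plausible. The third adds nothing for the BSC, but it can be decisive for large alphabets.

The low-rate reliability of a general DMC remains open, as does the question of whether the fixed-delay and anytime reliabilities always coincide. The codes here also have very large constants and a state that grows with time. It would be useful to attain the same exponents with the bounded computation of the schemes in [1].

## Appendix: Proof of Corollary 3.1

For $0<\rho\le\rho^*$, let $R_\rho=E_0(\rho)/\rho$. Theorem 3.5 gives $E_{\rm any}(R_\rho)=E_0(\rho)$. If $R<R_\rho$, run such a code for $n$ channel uses and decode its first $nR$ nats. Their delay is at least $n(1-R/R_\rho)-O(1)$, so the block exponent $E_0(\rho)-\rho R$ is approached.

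Let $R_1$ be the derivative of $E_0$ at $\rho^*$. For $R\ge R_1$, the claimed value is $E_{sp}(R)$, and [3] gives the converse. For $R<R_1$, the converse is the straight-line argument of [11], which runs as follows.

Let $n_1=\lfloor nR/R_1\rfloor$. For each message, output sequences correspond bijectively to noise sequences, even with feedback. A decoder with lists of size two at time $n_1$ assigns an average of $2^{n_1+1}e^{-nR}$ sequences to each message. Its error probability is therefore at least $e^{-n_1E_{sp}(R_1)-o(n)}$.

For each $y^{n_1}$, cap the joint masses of the messages at the third largest. The capped total is at least the error mass of the best list of size two. No message holds more than a third of this total, so the capped vector is a nonnegative combination of uniform distributions on triples. By Berlekamp's three-message result, each triple suffers error probability at least $e^{-(n-n_1)E_B-o(n)}$ in the remaining time.

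Since $E_{sp}(R_1)=E_B-\rho^*R_1$, the block exponent is at most

$$\frac R{R_1}E_{sp}(R_1)+\Big(1-\frac R{R_1}\Big)E_B=E_B-\rho^*R.\qquad\Box$$

## References

[1] A. Sahai, "Why block length and delay behave differently if feedback is present," arXiv:cs/0610138; journal version in *IEEE Trans. Inf. Theory*, 2008.

[2] R. G. Gallager, *Information Theory and Reliable Communication*, Wiley, 1968.

[3] R. L. Dobrushin, "An asymptotic bound for the probability error of information transmission through a channel without memory using the feedback," *Problemy Kibernetiki*, 1962.

[4] B. Nakiboğlu, "The sphere packing bound for DSPCs with feedback à la Augustin," arXiv:1806.11531.

[5] E. R. Berlekamp, *Block Coding with Noiseless Feedback*, Ph.D. thesis, MIT, 1964.

[6] M. V. Burnashev, "On the reliability function for a BSC with noiseless feedback at zero rate," *Probl. Peredachi Inf.*, vol. 58, no. 3, 2022.

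[7] K. Sh. Zigangirov, "Upper bounds for the error probability for channels with feedback," *Probl. Inf. Transm.*, 1970.

[8] A. G. D'yachkov, "Upper bounds on the error probability for discrete memoryless channels with feedback," *Probl. Inf. Transm.*, 1975.

[9] M. V. Burnashev, "On the reliability function of a binary symmetric channel with feedback," *Probl. Inf. Transm.*, 1988.

[10] B. Nakiboğlu, *Exponential Bounds on Error Probability with Feedback*, Ph.D. thesis, MIT, 2011.

[11] C. E. Shannon, R. G. Gallager and E. R. Berlekamp, "Lower bounds to error probability for coding on discrete memoryless channels, I and II," *Inform. Control*, 1967.

[12] M. V. Burnashev, "Data transmission over a discrete channel with feedback: random transmission time," *Probl. Inf. Transm.*, 1976.

[13] B. D. Kudryashov, "Message transmission over a discrete channel with noiseless feedback," *Probl. Inf. Transm.*, 1979.

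[14] G. D. Forney, "Convolutional codes II: maximum-likelihood decoding," *Inform. Control*, 1974.

[15] A. Sahai and S. Mitter, "The necessity and sufficiency of anytime capacity for stabilization of a linear system over a noisy communication link, Part I," arXiv:cs/0601007.

[16] T. Şimşek, R. Jain and P. Varaiya, "Scalar estimation and control with noisy binary observations," *IEEE Trans. Autom. Control*, 2004.

[17] A. Lalitha, A. Khina and T. Javidi, "Causal posterior matching and its applications," arXiv:2012.03492.

[18] E. Arıkan, "An inequality on guessing and its application to sequential decoding," *IEEE Trans. Inf. Theory*, 1996.

[19] M. Hayashi, "Discrimination of two channels by adaptive methods and its application to quantum system," *IEEE Trans. Inf. Theory*, 2009.

[20] D. Blackwell, "An analog of the minimax theorem for vector payoffs," *Pacific J. Math.*, 1956.

[21] N. Cesa-Bianchi and G. Lugosi, *Prediction, Learning, and Games*, Cambridge University Press, 2006.
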